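\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Zs}{Z^{\mathrm{s}}}
\newcommand{\Zw}{Z^{\mathrm{w}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{Anderson localization for quasiperiodic Schr\"odinger operators with rough potentials at almost every coupling}
\author{Claude}
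\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive complete Anderson localization and absolute continuity of the density of states from positivity of the Lyapunov exponent, for quasiperiodic potentials with any number of frequencies defined by piecewise $C^{1+\gamma}$ functions with almost everywhere nonzero gradient. The exponent is assumed to be locally uniformly positive on a half-line of couplings. The conclusions hold for almost every coupling in that half-line and almost every frequency and phase, and no energies are excluded. The main step is a conservation law: while the exponent stays positive, the spectral weight of the eigenfunctions whose energy moves with the phase is the same for almost all couplings.
\end{abstract}

\section{Introduction}

Consider the operators on $\ell^2(\Z)$ given by
\begin{equation}\label{op}
(H_\theta u)(n)=u(n-1)+u(n+1)+F(\theta+n\omega)u(n),\qquad F=g+\lambda f.
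\end{equation}
Here $\theta,\omega\in\T^d=\R^d/\Z^d$, $d\ge1$, the functions $f,g:\T^d\to\R$ are bounded, and $\lambda\in\R$ is the coupling. The main case is $g=0$, but a fixed background requires no extra work. The Lyapunov exponent is
\[
L(E)=\lim_{n\to\infty}\frac1n\int\ln\|T_n(\theta,E)\|\,d\theta,\qquad
T_n(\theta,E)=\prod_{j=n}^{1}\begin{pmatrix}E-F(\theta+j\omega)&-1\\1&0\end{pmatrix}.
\]
We write $\mu_\theta$ for the spectral measure of $H_\theta$ at $\delta_0$, and $\nu=\int\mu_\theta\,d\theta$ for the density of states measure. Dependence on $\lambda$ and $\omega$ is displayed only when needed.

For typical parameters, positivity of $L$ is expected to force Anderson localization, that is, a basis of exponentially decaying eigenfunctions. In the analytic category this is a theorem. It was proved for the cosine by Jitomirskaya \cite{J}, for general analytic potentials and almost every frequency by Bourgain and Goldstein \cite{BG}, and recently for $d=1$ and every Diophantine frequency by Ge and Jitomirskaya \cite{GJ}. Absolute continuity of $\nu$ in the analytic one-frequency setting is established in \cite{GS,GJ}. There are localization results in Gevrey classes \cite{El,K1,K2}. In finite smoothness, complete localization is known for potentials of a special shape, such as cosine-type ones at large coupling \cite{Si,FSW,FV} and monotone ones \cite{JK}.

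For rough potentials of arbitrary shape, positivity of $L$ has had two kinds of consequences. Jitomirskaya and Mavi \cite{JM} showed that for piecewise H\"older functions on $\T$ it gives subpolynomial bounds on the spread of wave packets. Such bounds are compatible with singular continuous spectrum. Chan, Goldstein and Schlag \cite{CGS} showed that for H\"older functions on $\T^2$ and almost every frequency and phase, generalized eigenfunctions decay exponentially provided the energy avoids a set $\mathcal E_\omega$ of Lebesgue measure zero; see also \cite{Bj,Ch}. Since spectral measures are singular when $L>0$, this does not by itself produce any eigenfunction. They asked whether, for a smooth potential with positive exponent, $\mathcal E_\omega$ could carry the whole spectral measure, making the spectrum purely singular continuous for almost every frequency. Our aim is to remove the exclusion of energies, for a given function $f$, by varying nothing but the coupling.

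Like \cite{JM}, we allow discontinuities. For a closed set $S\subset\T^d$ let $S_r=\{z:\dist(z,S)\le r\}$. For $0<\gamma\le1$, a bounded Borel function $f$ belongs to $PC^{1+\gamma}$ if there are a closed set $S$, possibly empty, and a constant $C$ such that $f$ is $C^1$ off $S$ and
\begin{equation}\label{class}
\begin{gathered}
|S_r|\le Cr^\gamma\quad(r>0),\qquad |\nabla f|\le C,\\
|\nabla f(z)-\nabla f(z')|\le C|z-z'|^\gamma\quad\text{if } |z-z'|<\dist(z,S).
\end{gathered}
\end{equation}
We use one set $S$ for both $f$ and $g$, and put all gradients equal to zero on $S$.

Define the critical coupling $\lambda_c(\omega)\in[-\infty,\infty]$ as the infimum of those $\lambda_0$ for which
\[
\inf_{\lambda\in\Lambda,\;E\in\R}L(\lambda,\omega,E)>0\quad\text{for every compact }\Lambda\subset(\lambda_0,\infty).
\]
If $L$ is continuous in $(\lambda,E)$, this condition just says that $L>0$ for $\lambda>\lambda_0$. We do not assume continuity.

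\begin{theorem}\label{main}
Let $f,g\in PC^{1+\gamma}$ with $\nabla f\neq0$ almost everywhere. For almost every $\omega$ and almost every $\lambda>\lambda_c(\omega)$ the following hold.
\begin{enumerate}
\item For almost every $\theta$, $H_\theta$ has an orthonormal basis of eigenfunctions. Each of them, with eigenvalue $E$, satisfies
\begin{equation}\label{rate}
\lim_{|n|\to\infty}\frac{\ln(\psi(n)^2+\psi(n+1)^2)}{2|n|}=-L(E).
\end{equation}
\item The measure $\nu$ is absolutely continuous.
\end{enumerate}
\end{theorem}

\begin{remark}
The coupling need not be large, and nothing is required of the number or the degeneracy of the critical points of $f$. Part 1 gives
\[
\lim_{R\to\infty}\ \sup_{t\in\R}\sum_{|n|>R}|\langle\delta_n,e^{-itH_\theta}\delta_0\rangle|^2=0 .
\]
So in this setting the windows of size $T^\zeta$ in \cite{JM} can be replaced by windows of fixed size.
\end{remark}

\begin{remark}
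The proof uses positivity at all couplings above the given one. We do not know whether positivity at one coupling suffices, whether the exceptional couplings can be removed, or whether H\"older regularity is enough.
\end{remark}

Any large coupling lower bound on $L$ now yields localization. For instance, localization for the almost Mathieu operator survives a rough background of any size in additional frequencies, down to the usual critical coupling.

\begin{corollary}
Let $F(\theta)=2\lambda\cos2\pi\theta_1+g(\theta_2,\dots,\theta_d)$ with $g\in PC^{1+\gamma}$, for example a step function. Both conclusions of Theorem \ref{main} hold for almost every $\omega$ and almost every $\lambda>1$.
\end{corollary}

\begin{proof}
We use Herman's argument \cite{He}. For fixed $\theta_2,\dots,\theta_d$, the matrix $\zeta^nT_n$ is a polynomial in $\zeta=e^{2\pi i\theta_1}$ with norm $\lambda^n$ at $\zeta=0$. Hence $L\ge\ln\lambda$ and $\lambda_c\le1$.
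\end{proof}

\begin{corollary}
Let $g=0$ and let $f$ be a Gevrey function on $\T$ or $\T^2$ that has, at each point, a nonzero derivative of some positive order. For almost every $\omega$, $\nu$ is absolutely continuous for almost every sufficiently large $\lambda$.
\end{corollary}

\begin{proof}
By \cite{K1,K2}, for almost every $\omega$ one has $L\ge c\ln\lambda$ at all energies once $\lambda$ is large. All derivatives of $\nabla f$ vanish almost everywhere on $\{\nabla f=0\}$, so this set is null.
\end{proof}

Theorem \ref{main} comes from a conservation law. Define the \emph{velocity} of a real unit vector $\phi\in\ell^2(\Z)$ by
\[
v(\phi)=\sum_n\nabla F(\theta+n\omega)\,\phi(n)^2\in\R^d .
\]
For an eigenvector in a finite box, this is the gradient of the eigenvalue in $\theta$. Call a normalized eigenfunction $\psi$ of $H_\theta$ \emph{moving} if its eigenvalue has $L(E)>0$, it satisfies \eqref{rate}, and $v(\psi)\ne0$. Let $\cM_\theta$ be the set of eigenvalues of moving eigenfunctions, and put
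\[
M(\lambda,\omega)=\int\mu_\theta(\cM_\theta)\,d\theta\in[0,1].
\]

\begin{theorem}\label{cons}
Let $f,g\in PC^{1+\gamma}$. For almost every $\omega$ the following hold.
\begin{enumerate}
\item $M(\cdot,\omega)$ is almost everywhere constant on every interval $\Lambda$ such that $\inf_{\Lambda\times\R}L>0$.
\item $M(\lambda,\omega)\ge|\{\nabla f\ne0\}|$ for almost every $\lambda>\lambda_c(\omega)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Here $f$ may have flat pieces. In particular, for every nonconstant smooth $f$, the scenario in the question of \cite{CGS} is ruled out at almost every coupling above $\lambda_c$.
\end{remark}

The only analyticity we use is that of \eqref{op} in $\lambda$. The eigenvalues of a box of size $N$ form an algebraic curve with $N$ sheets over the $\lambda$-plane. On this curve, velocities and squared boundary values of eigenvectors are rational functions of degree $O(N^2)$. By the length--area method, the cost of changing such a function by a factor $e^{cN}$ on a proportion of the sheets is comparable to this degree. This yields
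\begin{equation}\label{bbm}
\int_\Lambda\int_\Lambda\frac{|M(\lambda)-M(\lambda')|}{|\lambda-\lambda'|^2}\,d\lambda\,d\lambda'<\infty,
\end{equation}
which forces $M$ to be constant by an observation of Bourgain, Brezis and Mironescu; see \cite{Br}. The constant is then estimated at $\lambda=\infty$ by subharmonicity, in the spirit of \cite{He}.

In Section \ref{KL} we state the key lemmas and deduce the theorems. Section \ref{SC} contains the complex analysis, which applies to arbitrary potentials. Section \ref{V} assigns a velocity to generalized eigenvalues and shows that nonzero velocity implies decay. That section has several precursors. Its Green's function bound is a variant of the determinant estimates in \cite{CGS,JK}. Velocities of approximate eigenfunctions are compared in the analytic setting in \cite{GJ}, and the Hellmann--Feynman formula in the frequency is used to exclude resonances for monotone potentials in \cite{JSY}. The remaining key lemmas are proved in Section \ref{PL}.

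\section{Key lemmas}\label{KL}

For an interval $I\subset\Z$, let $H_I$ be the restriction of $H_\theta$ to $I$, and let $P_I(E)=\det(E-H_I)$, with $P_\emptyset=1$. Vectors are real and are extended by zero. We use the Thouless formula $L(z)=\int\ln|z-x|\,d\nu(x)$, the simplicity of eigenvalues, and Schnol's theorem, which says that $\mu_\theta$-almost every $E$ is a generalized eigenvalue, meaning that $H_\theta u=Eu$ has a nonzero polynomially bounded solution; see \cite{CFKS}. Note that $\mu_{\theta+n\omega}$ is the spectral measure of $H_\theta$ at $\delta_n$, and that $\cM_{\theta+n\omega}=\cM_\theta$. The functions of the parameters that we integrate are Borel by routine arguments; for $\lambda_c$ this follows from upper semicontinuity of $L$ in $\omega$.

Fix
\[
A=20+20/\gamma,\qquad b=1/(3A).
\]
A \emph{$\delta$-quasimode at $E$ on $I$} is a unit vector $\phi\in\ell^2(I)$ with $\|(H_I-E)\phi\|\le\delta$. For finitely supported $\phi$ we also need the analogue of $v$ for the frequency,
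\[
w(\phi)=\sum_n n\,\nabla F(\theta+n\omega)\,\phi(n)^2 .
\]
Recall that $\omega$ is Diophantine if $\dist(k\cdot\omega,\Z)\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all nonzero $k\in\Z^d$. Given $F$, call $(\omega,\theta)$ \emph{regular} if $\omega$ is Diophantine and the following holds for all large $N$.
\begin{itemize}
\item[$(R_N)$] Any two $N^{-A}$-quasimodes $\phi,\phi'$ at the same real energy, on any two subintervals of $[-2N,2N]$, satisfy
\[
|v(\phi)-v(\phi')|+|w(\phi)-w(\phi')|\le N^{-2}.
\]
\end{itemize}
Call $\omega$ regular if $(\omega,\theta)$ is regular for almost every $\theta$.

\begin{lemma}\label{reg}
For each $F\in PC^{1+\gamma}$, almost every $\omega$ is regular.
\end{lemma}

We will measure $M$ in finite volume. To avoid losing eigenfunctions near the ends of a box, we use the overlapping boxes
\[
I_k=(kN-N,\,kN+2N],\qquad 1\le k\le N .
\]
A \emph{$(\delta,\eta,\rho)$-system} is a set of pairs $(k,\xi)$, with $\xi\in\spec H_{I_k}$, such that:
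\begin{itemize}
\item[(a)] the normalized eigenvector $\phi$ of each member has $|\phi|\le\delta$ at both endpoints of $I_k$;
\item[(b)] each such $\phi$ has $|v(\phi)|\ge\eta$;
\item[(c)] any two members $(k,\xi)$, $(k',\xi')$ with $0<|k-k'|\le2$ have $|\xi-\xi'|\ge\rho$.
\end{itemize}
Let $Z_N(\delta,\eta,\rho)$ be $N^{-2}$ times the $\theta$-average of the largest size of such a system. Thus $0\le Z_N\le3$. We use a strong and a weak choice of parameters:
\[
\Zs_N(c)=Z_N\big(e^{-cN/2},\,1/N,\,e^{-cN/16}\big),\qquad
\Zw_N(a)=Z_N\big(e^{-aN},\,e^{-abN},\,e^{-aN/2}\big).
\]
The next two lemmas say that moving eigenfunctions produce strong systems, and that even weak systems can only come from moving eigenfunctions.

\begin{lemma}\label{lower}
If $\omega$ is regular and $L\ge c>0$ on $\R$, then $\liminf_N\Zs_N(c)\ge M$.
\end{lemma}

\begin{lemma}\label{upper}
If $\omega$ is regular and $L>0$ on $\R$, then $\limsup_N\Zw_N(a)\le M$ for every $a>0$.
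\end{lemma}

The room between the two choices lets us move in $\lambda$. The following two lemmas make no assumption on $L$.

\begin{lemma}\label{transport}
Fix $\omega$ and $c>0$. For large $N$ there are functions $\epsilon_N\ge0$ on $\R^2$ such that
\[
\Zs_N(c;\lambda)\le\Zw_N(c/4;\lambda')+\epsilon_N(\lambda,\lambda')\quad\text{for almost every }(\lambda,\lambda'),
\]
and
\[
\sup_N\iint\frac{\epsilon_N(\lambda,\lambda')}{|\lambda-\lambda'|^2}\,d\lambda\,d\lambda'<\infty .
\]
\end{lemma}

\begin{lemma}\label{infty}
For every $\epsilon>0$ there are $a,r_0>0$ such that, for all large $N$, all $0<r\le r_0$ and all Borel sets $\Omega\subset\T^d$,
\[
\frac1r\int_0^r\!\int_\Omega\Zw_N(a;1/t,\omega)\,d\omega\,dt\ \ge\ |\{\nabla f\ne0\}|\,|\Omega|-\epsilon .
\]
\end{lemma}

Finally, moving eigenvalues avoid null sets.

\begin{lemma}\label{ac}
For any $F\in PC^{1+\gamma}$, any $\omega$ and any Borel set $B\subset\R$ with $|B|=0$, we have $\cM_\theta\cap B=\emptyset$ for almost every $\theta$.
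\end{lemma}

\begin{proof}[Proof of Theorem \ref{cons}]
By Lemma \ref{reg} and Fubini's theorem, almost every $\omega$ is regular for almost every $\lambda$. We consider only such $\omega$.

Suppose $L\ge c>0$ on $\Lambda\times\R$. Lemmas \ref{lower}, \ref{upper} and \ref{transport} give
\[
M(\lambda)-M(\lambda')\le\liminf_N\epsilon_N(\lambda,\lambda')
\]
for almost every pair in $\Lambda^2$. Fatou's lemma and symmetry give \eqref{bbm}. Let $D(y)$ be the integral of $|M(\lambda+y)-M(\lambda)|$ over $\Lambda\cap(\Lambda-y)$. Then $\int_0^1D(y)y^{-2}dy<\infty$, so $D(y_j)/y_j\to0$ for some $y_j\downarrow0$. Therefore $M'=0$ as a distribution, which proves part 1.

It follows that $M(\cdot,\omega)$ has an almost sure value $M_\infty(\omega)$ on $(\lambda_c(\omega),\infty)$. Put $m_0=|\{\nabla f\neq0\}|$, fix $\lambda_1>0$, and let
\[
\Omega=\{\omega:\lambda_c(\omega)<\lambda_1,\ M_\infty(\omega)<m_0\}.
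\]
Apply Lemma \ref{infty} with $r<1/\lambda_1$. Lemma \ref{upper} and the reverse Fatou lemma give $\int_\Omega M_\infty\ge m_0|\Omega|-\epsilon$. As $\epsilon$ is arbitrary, $|\Omega|=0$. Letting $\lambda_1\to\infty$ proves part 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{cons} we may assume $M=1$. Then for almost every $\theta$ we have $\mu_{\theta+n\omega}(\cM_\theta)=1$ for all $n$. So every $\delta_n$ lies in the closed span of the moving eigenfunctions, which is part 1. If $|B|=0$, then $\nu(B)=\int\mu_\theta(B\cap\cM_\theta)\,d\theta=0$ by Lemma \ref{ac}.
\end{proof}

\section{Spectral curves}\label{SC}

For real $\lambda\ne\lambda'$, let $\Gamma_{\lambda\lambda'}$ be the path from $\lambda$ to $\lambda'$ made of two segments that meet at $\frac12(\lambda+\lambda')+\frac i2|\lambda-\lambda'|$. For almost every pair it avoids a given finite set $\cB\subset\C$.

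\begin{lemma}\label{la}
Let $\pi:\Sigma\to\C\setminus\cB$ be a finite unramified covering, not necessarily connected. Let $R$ be holomorphic on $\Sigma$ and take almost every complex value at most $D$ times. For $0<r<r'$, let $n(\lambda,\lambda')$ be the number of lifts of $\Gamma_{\lambda\lambda'}$ that have $|R|\le r$ at one endpoint and $|R|\ge r'$ at the other. Then, with an absolute constant $C$,
\[
\iint\frac{n(\lambda,\lambda')}{|\lambda-\lambda'|^2}\,d\lambda\,d\lambda'\le\frac{CD}{\ln(r'/r)} .
\]
\end{lemma}

\begin{proof}
Put $\ell=\ln(r'/r)$. Let $h=|R'/R|$ where $r<|R|<r'$ and $h=0$ elsewhere, the derivative being taken in $z=\pi(p)$. Set $\varrho(z)^2=\sum_{\pi(p)=z}h(p)^2$. By the area formula,
\begin{equation}\label{area}
\int_\C\varrho^2\le D\int_{r<|\zeta|<r'}\frac{d^2\zeta}{|\zeta|^2}=2\pi D\ell .
\end{equation}
The integral of $h\,|dz|$ along each counted lift is at least $\ell$. Sum over these lifts and apply the Cauchy--Schwarz inequality in each fiber. For $\lambda'=\lambda+2y$, $y>0$, we get
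\[
\ell\sqrt{n(\lambda,\lambda')}\le\int_{\Gamma_{\lambda\lambda'}}\varrho\,|dz|
=\sqrt2\int_0^y\big[\varrho(\lambda+s+is)+\varrho(\lambda'-s+is)\big]\,ds .
\]
Hardy's inequality gives
\[
\int_\R\int_0^\infty\Big(\frac1y\int_0^y\varrho(\lambda+s+is)\,ds\Big)^2dy\,d\lambda
\le4\int_\R\int_0^\infty\varrho(\lambda+s+is)^2\,ds\,d\lambda\le4\int_\C\varrho^2 .
\]
The second segment is handled in the same way in the variables $(\lambda',y)$. Since $n$ is symmetric, \eqref{area} completes the proof.
\end{proof}

Let $H_I(z)$ be the box operator with coupling $z\in\C$, where $I=[p,q]$ and $|I|=n$. The polynomial $P_I(z,E)$ has total degree $n$ and is monic in $E$. Its roots in $E$ are simple for real $z$, and hence for all $z$ outside a finite set $\cB$. So
\[
\Sigma_I=\{(z,E):P_I(z,E)=0,\ z\notin\cB\}
\]
is an unramified covering with $n$ sheets. When several intervals are involved, we take $\cB$ large enough for all of them. The functions
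\begin{equation}\label{res}
R_x=\frac{P_{[p,x-1]}\,P_{[x+1,q]}}{\partial_EP_I},\qquad x\in I,
\end{equation}
are holomorphic on $\Sigma_I$. By Cramer's rule, $R_x$ is the residue of $(E-H_I)^{-1}(x,x)$. Over real $z$ it therefore equals $\phi(x)^2$, where $\phi$ is the normalized eigenvector.

\begin{lemma}\label{bezout}
Let $|I|=|J|=n$. Each of the following functions takes all but finitely many values at most $n^2$ times:
\begin{enumerate}
\item $\sum_x(c_x+zc_x')R_x$ on $\Sigma_I$, for any constants $c_x,c_x'$;
\item $E-E'$ on the covering $\Sigma_{I,J}=\{(z,E,E'):(z,E)\in\Sigma_I,\ (z,E')\in\Sigma_J\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Exclude the finitely many values taken on components where the function is constant. For any other value $\zeta$, the preimage is countable. It corresponds to the common zeros, with $z\notin\cB$, of $P_I$ and a second polynomial of degree at most $n$. In case 1 this polynomial is the numerator minus $\zeta\,\partial_EP_I$, and in case 2 it is $P_J(z,E-\zeta)$. As $P_I$ has finitely many zeros over $\cB$, the two polynomials have no common factor, and B\'ezout's theorem applies.
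\end{proof}

At infinite coupling we will use the following mean value inequality on a segment.

\begin{lemma}\label{seg}
For each $\kappa>0$ there is $r_1>0$ such that every nonnegative superharmonic function $u$ on the unit disk satisfies
\[
\frac1r\int_0^ru(t)\,dt\le(1+\kappa)\,u(0),\qquad 0<r\le r_1 .
\]
\end{lemma}

\begin{proof}
By the Riesz decomposition, it suffices to treat nonnegative harmonic functions and the Green functions $G_\zeta(t)=\ln(|1-\bar\zeta t|/|t-\zeta|)$. For the former, and for $|\zeta|\ge\sqrt r$, use Harnack's inequality in the disk of radius $\sqrt r$. Now let $|\zeta|<\sqrt r$. The function $x\mapsto\frac1x\int_0^x\ln|1-s|\,ds$ is bounded below on $(0,\infty)$, and $|t-\zeta|\ge|t-|\zeta||$. Hence the average of $G_\zeta$ over $[0,r]$ is at most $G_\zeta(0)+C$, while $G_\zeta(0)\ge\frac12\ln(1/r)$.
\end{proof}

\section{Velocities}\label{V}

In this section $F\in PC^{1+\gamma}$ is fixed. We begin by showing that a polynomial distance to the spectrum of a box already forces decay of its Green's function $G_I=(H_I-E)^{-1}$.

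For Diophantine $\omega$ there is $\sigma\in(0,1)$ such that
\begin{equation}\label{birk}
\Big|\frac1n\sum_{j=1}^n\varphi(\theta+j\omega)-\int\varphi\Big|\le C\Lip(\varphi)\,n^{-\sigma}
\end{equation}
for all $\theta$ and all Lipschitz $\varphi$ on $\T^d$. This standard bound follows by replacing $\varphi$ with its Fej\'er mean of order a small power of $n$ and summing geometric series.

\begin{lemma}\label{ids}
If $\omega$ is Diophantine, there is $\sigma_0\in(0,1)$ such that for all $\theta$, all intervals $I$ of length $n$ and all Lipschitz $\varphi:\R\to\R$,
\[
\Big|\frac1n\tr\varphi(H_I)-\int\varphi\,d\nu\Big|\le C\Lip(\varphi)\,n^{-\sigma_0}.
\]
\end{lemma}

\begin{proof}
Take $\Lip(\varphi)=1$ and put $\Phi(\theta)=\frac1n\tr\varphi(H_{[1,n]})$. By Lidskii's inequality \cite{Bh}, $|\tr\varphi(X)-\tr\varphi(Y)|$ is at most the trace norm of $X-Y$. Cutting a long interval into pieces of length $n$ therefore gives $|\int\Phi-\int\varphi\,d\nu|\le2/n$. Comparing $H_{[1,n]}$ and $H_{[2,n+1]}$ with $H_{[2,n]}\oplus0$ gives $|\Phi(\theta+\omega)-\Phi(\theta)|\le C/n$.

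Let $r=n^{-\sigma/(2d+3)}$, with $n$ large. Apply \eqref{birk} to a $1/r$-Lipschitz function between $1_{S_r}$ and $1_{S_{2r}}$. We see that $\theta+j\omega\in S_r$ for at most $Cr^\gamma n$ indices $j\in[1,n]$. Hence $|\Phi(\theta)-\Phi(\theta')|\le Cr^\gamma$ whenever $|\theta-\theta'|\le r$. Applying \eqref{birk} to $(r-|z-z_0|)_+$ shows that any $\lceil\sqrt n\,\rceil$ consecutive points of an orbit are $r$-dense. So the oscillation of $\Phi$ is at most $C(r^\gamma+n^{-1/2})$.
\end{proof}

\begin{lemma}\label{green}
Let $\omega$ be Diophantine, $E\in\R$, $B\ge1$ and $\epsilon>0$. If $n=|I|$ is large, then for all $\theta$
\begin{equation}\label{updet}
|P_I(E)|\le e^{(L(E)+\epsilon)n}.
\end{equation}
If moreover $\dist(E,\spec H_I)\ge n^{-B}$, then
\[
|G_I(x,y)|\le e^{-L(E)|x-y|+\epsilon n},\qquad x,y\in I .
\]
\end{lemma}

\begin{proof}
The function
\[
h(\tau)=\frac1n\ln|P_I(E+in^{-\tau})|=\frac1{2n}\sum_{\xi\in\spec H_I}\ln\big((E-\xi)^2+n^{-2\tau}\big)
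\]
is convex and decreasing. Put $s=\sigma_0/3$. By the Thouless formula, $L(E+i\eta)\downarrow L(E)$ as $\eta\downarrow0$. Lemma \ref{ids} thus shows that $h(s)$ and $h(2s)$ both equal $L(E)+o(1)$, uniformly in $\theta$ and in the position of $I$. This gives \eqref{updet}. By convexity,
\[
h(B+1)\ge h(2s)-\frac{B+1-2s}{s}\big(h(s)-h(2s)\big)=L(E)-o(1).
\]
Under the distance assumption, $\frac1n\ln|P_I(E)|\ge h(B+1)-n^{-2}$. For $I=[p,q]$ and $x\le y$ we have $|G_I(x,y)|=|P_{[p,x-1]}P_{[y+1,q]}/P_I|$. It remains to bound the numerator by \eqref{updet} with a smaller $\epsilon$, short intervals contributing only a constant factor.
\end{proof}

Lemma \ref{reg} will follow from a fact about linear pencils. Its advantage is that no separation of eigenvalues is needed.

\begin{lemma}\label{pencil}
Let $X,W$ be Hermitian $D\times D$ matrices and $\delta,\eta>0$. The set of $s\in\R$ for which some unit vector $\Phi$ satisfies
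\[
\|(X+sW)\Phi\|\le\delta,\qquad|\langle\Phi,W\Phi\rangle|\ge\eta
\]
has measure at most $96D\|W\|^2\delta\eta^{-3}$.
\end{lemma}

\begin{proof}
Assume $W\ne0$. Put $\rho=4\|W\|\delta/\eta$, $\varphi(x)=\sqrt{x^2+\rho^2}$ and $h(s)=\tr\varphi(X+sW)$. Let $\Pi_s$ be the spectral projection of $X+sW$ onto $[-\rho,\rho]$. We have $|h'|\le D\|W\|$. In an eigenbasis of $X+sW$, with eigenvalues $x_i$,
\[
h''(s)=\sum_{i,j}\frac{\varphi'(x_i)-\varphi'(x_j)}{x_i-x_j}\,|W_{ij}|^2\ \ge\ \frac1{3\rho}\,\|\Pi_sW\Pi_s\|^2 .
\]
Here the quotient means $\varphi''(x_i)$ when $x_i=x_j$. The inequality holds because $\varphi$ is convex and $\varphi''\ge1/(3\rho)$ on $[-\rho,\rho]$. Thus $\int\|\Pi_sW\Pi_s\|^2ds\le6\rho D\|W\|$.

For $s$ in the set, $\|(1-\Pi_s)\Phi\|\le\delta/\rho=\eta/(4\|W\|)$, and so $\|\Pi_sW\Pi_s\|\ge\eta/2$. Chebyshev's inequality gives the bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
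Put $\ell=N^{-20/\gamma}$ and $\delta=N^{-A}=\ell^{1+\gamma}$. First discard the pairs $(\omega,\theta)$ with $\theta+n\omega\in S_{2N\ell}$ for some $|n|\le2N$. They have measure at most $CN^{-18}$.

Fix intervals $I,J\subset[-2N,2N]$. Let $s$ be one of the $2d$ coordinates of $(\omega,\theta)$, freeze the others, and consider
\[
\cK(s)=H_I\otimes1-1\otimes H_J .
\]
If $\phi,\phi'$ are $\delta$-quasimodes at the same energy on $I$ and $J$, then $\Phi=\phi\otimes\phi'$ satisfies $\|\cK(s)\Phi\|\le2\delta$. Moreover $\langle\Phi,\cK'(s)\Phi\rangle$ is the corresponding component of $v(\phi)-v(\phi')$ or of $w(\phi)-w(\phi')$. So if $(R_N)$ fails, then for some $I$, $J$ and coordinate $s$ there is a unit vector with
\begin{equation}\label{bad}
\|\cK(s)\Phi\|\le2\delta,\qquad|\langle\Phi,\cK'(s)\Phi\rangle|\ge N^{-2}/(2d).
\end{equation}

Divide $[0,1]$ into at most $2/\ell$ intervals of length at most $\ell$. Take one that contains an undiscarded point $s_0$, and let $W=\cK'(s_0)$. Then $\|W\|\le CN$, and on this interval \eqref{class} gives
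\[
\|\cK'(s)-W\|\le CN^2\ell^\gamma=CN^{-18},\qquad
\|\cK(s)-\cK(s_0)-(s-s_0)W\|\le CN^2\delta .
\]
Apply Lemma \ref{pencil} with dimension at most $CN^2$, with $CN^2\delta$ in place of $\delta$, and with $\eta=N^{-2}/(4d)$. Within this interval, \eqref{bad} holds on a set of measure at most $CN^{12}\delta$. Summing over the intervals gives $CN^{12}\ell^\gamma=CN^{-8}$.

There are at most $CN^4$ choices of $I$, $J$ and $s$. Hence $(R_N)$ fails on a set of measure at most $CN^{-4}$, and the Borel--Cantelli lemma applies.
\end{proof}

For a vector supported near $y$ we have $w\approx yv$. So the pair $(v,w)$ determines the position of a quasimode whenever $v\neq0$. This is the reason for part 2 below.

\begin{proposition}\label{vel}
Let $(\omega,\theta)$ be regular and let $E$ be a generalized eigenvalue with $L(E)>0$. There are $v(E),w(E)\in\R^d$ and $N_0=N_0(\theta,E)<\infty$ with the following properties.
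\begin{enumerate}
\item For $N\ge N_0$, every $N^{-A}$-quasimode $\phi$ at $E$ on a subinterval of $[-2N,2N]$ satisfies $|v(\phi)-v(E)|+|w(\phi)-w(E)|\le3/N$.
\item Suppose $v(E)\ne0$, and let $0<\epsilon<L(E)$. For all large $N$, every interval $I\ni0$, finite or not, every $x\in I$ with $|x|=N$ and every $\phi:I\to\R$,
\begin{equation}\label{decay}
|\phi(x)|\le e^{-(L(E)-\epsilon)N}\max|\phi|+N^{A+1}\max|(H_I-E)\phi|,
\end{equation}
where the maxima are over $I\cap[-2N,2N]$.
\item $E\in\cM_\theta$ if and only if $v(E)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u\ne0$ be a real polynomially bounded solution. For all large $N$, the operator $H_{[-N,N]}$ has a normalized eigenvector $\phi_N$ with eigenvalue within $N^{-A}$ of $E$. Otherwise Lemma \ref{green} would apply along a sequence of $N$, and expressing $u(0),u(1)$ through $u(\pm(N+1))$ would give $u(0)=u(1)=0$.

By $(R_N)$, the pairs $(v(\phi_N),w(\phi_N))$ at $N$ and $N+1$ differ by at most $N^{-2}$. They converge to a limit $(v(E),w(E))$, with error at most $2/N$. Comparing any other quasimode with $\phi_N$ gives part 1.

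For part 2, let $m=\lfloor\sqrt N\rfloor$. For $y\in I$ with $N^{3/4}\le|y|\le2N-m$, put $J=I\cap(y-m,y+m)$, so that $m\le|J|<2m$. Every unit vector $\chi$ on $J$ has $|w(\chi)-yv(\chi)|\le Cm$. If $\chi$ were an $N^{-A}$-quasimode at $E$, part 1 would give
\[
|y|\,\big(|v(E)|-3/N\big)\le|w(E)|+3/N+Cm,
\]
which is false for large $N$. Hence $\|G_J\|\le N^A\le|J|^{3A}$. Lemma \ref{green} and the resolvent identity now give
\[
|\phi(y)|\le e^{-(L(E)-\epsilon/2)m}\max_\pm|\phi(y\pm m)|+2mN^A\max|(H_I-E)\phi|,
\]
where $\phi=0$ outside $I$. Starting at $x$, iterate this $\lfloor(N-N^{3/4})/m\rfloor$ times. The error terms form a geometric series with ratio at most $1/2$, and \eqref{decay} follows.

If $v(E)\ne0$, take $I=\Z$ and $\phi=u$ in \eqref{decay}. This gives the upper bound in \eqref{rate}. The lower bound follows from \eqref{updet}, since transfer matrices are unimodular and their entries are box determinants up to sign. Finally, for any normalized exponentially decaying eigenfunction $\psi$ at $E$, the normalized restrictions to $[-N,N]$ are $N^{-A}$-quasimodes for large $N$. So $v(\psi)=v(E)$ by part 1, and part 3 follows.
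\end{proof}

\section{Proof of the main lemmas}\label{PL}

\begin{proof}[Proof of Lemma \ref{lower}]
We count eigenfunctions up to sign. Define the center of a moving eigenfunction $\psi$ as the leftmost site where $|\psi|$ is largest. By translation invariance,
\begin{equation}\label{mtp}
\begin{split}
\int\#\{\psi\text{ moving, with center }0\}\,d\theta
&=\sum_x\int\sum_{\text{center}(\psi)=0}\psi(x)^2\,d\theta\\
&=\sum_x\int\sum_{\text{center}(\psi)=-x}\psi(0)^2\,d\theta=M .
\end{split}
\end{equation}
Call a moving $\psi$ with center $0$ and eigenvalue $E$ \emph{$N$-stable} if the following two conditions hold.
\begin{itemize}
\item[(i)] Whenever $[-N,N]\subset I\subset[-2N,2N]$, the operator $H_I$ has an eigenvalue $\xi$ with $|\xi-E|\le e^{-cN/2}$ whose normalized eigenvector has modulus at most $e^{-cN/2}$ at both endpoints.
\item[(ii)] Every unit vector $\chi$ supported in $[-4N,4N]$ with $\|(H_\theta-E)\chi\|\le e^{-cN/20}$ satisfies $|\langle\chi,\psi\rangle|>3/4$ and $|v(\chi)|\ge1/N$.
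\end{itemize}
For other centers, translate the definition.

If $(\omega,\theta)$ is regular, every moving $\psi$ with center $0$ is $N$-stable for all large $N$. Indeed, restricting $\psi$ to $I$ produces an eigenvalue with $|\xi-E|\le e^{-3cN/4}$. By \eqref{decay}, its eigenvector is at most $(1+(2N)^{A+1})e^{-3cN/4}$ at the endpoints, which gives (i). For (ii), take any such vectors $\chi_N$ along a sequence $N\to\infty$. By \eqref{decay} there is a fixed $N_1$ with
\[
|\chi_N(x)|\le e^{-c|x|/2}+(4N)^{A+1}e^{-cN/20},\qquad N_1\le|x|\le4N .
\]
So the sequence is precompact in $\ell^2$. Its limit points are normalized eigenfunctions at $E$, hence equal $\pm\psi$. Since $v$ is continuous and $v(\psi)\ne0$, (ii) follows.

By \eqref{mtp} and dominated convergence, the mean number of $N$-stable eigenfunctions with a given center tends to $M$. For each $1\le k\le N$ and each $N$-stable $\psi$ centered in $(kN,kN+N]$, apply (i) to $I_k$. We obtain a pair $(k,\xi)$ whose eigenvector $\phi$ satisfies (a). Also $\|(H_\theta-E)\phi\|\le3e^{-cN/2}$, so (ii) gives (b) and $|\langle\phi,\psi\rangle|>3/4$.

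Suppose two different eigenfunctions $\psi,\psi'$ gave pairs with $|k-k'|\le2$ and $|\xi-\xi'|<e^{-cN/16}$. Then (ii) for $\psi$ would apply to $\phi'$ as well. The unit vector $\phi'$ would have inner products of modulus above $3/4$ with both $\psi$ and $\psi'$, contradicting Bessel's inequality. So the pairs are distinct and satisfy (c). They form a strong system of mean size $N^2(M-o(1))$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{upper}]
Put $\delta=e^{-aN}$, $N'=\lfloor\delta^{-1/(2A)}\rfloor$ and $Q=[1,N^2+2N]$. Take a weak system with $m$ members, eigenvalues $\xi_j$ and eigenvectors $\phi_j$. By (a), $\|(H_\theta-\xi_j)\phi_j\|\le2\delta$. Two different $\phi_j$ are orthogonal if they come from the same box or from disjoint boxes. Otherwise (c) bounds their inner product by $4\delta/\delta^{1/2}$. Since $m\le3N^2$, the Gram matrix has norm at most $1+12N^2\delta^{1/2}$. Therefore $\sum_j\langle\phi_j,\cdot\rangle\phi_j\le(1+o(1))1_Q$, uniformly in $\theta$.

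Let $B=\bigcup_j[\xi_j-\delta^{1/2},\xi_j+\delta^{1/2}]$. Then $\|1_B(H_\theta)\phi_j\|^2\ge1-4\delta$, and taking traces against $1_B(H_\theta)$ gives
\begin{equation}\label{count}
(1-4\delta)\,m\le(1+o(1))\sum_{x\in Q}\mu_{\theta+x\omega}(B).
\end{equation}
Let $N$ be large, $E\in B$ and $x\in Q$. Some $\phi_j$ is an $(N')^{-A}$-quasimode at $E$ on a subinterval of $x+[-2N',2N']$, and $|v(\phi_j)|\ge\delta^{1/(3A)}>3/N'$. Suppose $(\omega,\theta+x\omega)$ is regular and $E$ is a generalized eigenvalue with $N_0(\theta+x\omega,E)\le N'$. Then $v(E)\ne0$ by part 1 of Proposition \ref{vel}, so $E\in\cM_{\theta+x\omega}$ by part 3.

By Schnol's theorem, for almost every $\theta$ and with $\theta'=\theta+x\omega$,
\[
\mu_{\theta'}(B)\le\mu_{\theta'}(\cM_{\theta'})+\mu_{\theta'}\{E:N_0(\theta',E)>N'\}.
\]
The right side does not depend on the system, and its mean tends to $M$ by dominated convergence. Insert this in \eqref{count}, integrate, and divide by $N^2$.
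\end{proof}

\begin{proof}[Proof of Lemma \ref{transport}]
Fix $\theta$. For almost every $(\lambda,\lambda')$, analytic continuation along $\Gamma_{\lambda\lambda'}$ gives, for each $k$, a bijection between the spectra of $H_{I_k}(\lambda)$ and $H_{I_k}(\lambda')$. Continue a strong system at $\lambda$ in this way. Delete every member that violates (a) or (b) for the weak parameters with $a=c/4$, and both members of every pair that violates (c). What remains is a weak system at $\lambda'$.

Each violation is witnessed by a lift of $\Gamma_{\lambda\lambda'}$ along which one of the following happens.
\begin{itemize}
\item For an endpoint $x$ of $I_k$, $|R_x|$ goes from at most $e^{-cN}$ to at least $e^{-cN/2}$.
\item The modulus of some component of $\sum_x(\nabla g+z\nabla f)(\theta+x\omega)\,R_x$ on $\Sigma_{I_k}$ goes from at least $1/(dN)$ to at most $e^{-bcN/4}$.
\item On $\Sigma_{I_k,I_{k'}}$ with $0<|k-k'|\le2$, $|E-E'|$ goes from at least $e^{-cN/16}$ to at most $e^{-cN/8}$.
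\end{itemize}
Let $n_\theta(\lambda,\lambda')$ be the total number of such lifts. At most $2n_\theta$ members are deleted. The list involves at most $CN$ functions. By Lemma \ref{bezout}, Lemma \ref{la} applies to each of them with $D=9N^2$, and with $\ln(r'/r)\ge c'N$ for large $N$. Hence
\[
\iint\frac{n_\theta(\lambda,\lambda')}{|\lambda-\lambda'|^2}\,d\lambda\,d\lambda'\le CN\cdot\frac{N^2}{N}=CN^2,
\]
with $C$ depending only on $c$, $d$ and $\gamma$. By Fubini's theorem, $\epsilon_N=2N^{-2}\int n_\theta\,d\theta$ has both required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{infty}]
Fix $0<\kappa<1/4$ with $6\kappa\le\epsilon$. Let $n=3N$, $m=\lceil\kappa n\rceil$, $I=I_1=[1,n]$ and $f_x=f(\theta+x\omega)$. The matrix $tH_J(1/t)$ has diagonal entries $(f+tg)(\theta+x\omega)$ and off-diagonal entries $t$. So $p_J(t,\xi)=\det(\xi-tH_J(1/t))$ is a polynomial in $(t,\xi)$. Put
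\[
q=\sum_{x\in I}(\nabla f+t\nabla g)(\theta+x\omega)\,p_{[1,x-1]}\,p_{[x+1,n]},\qquad
p_-=p_{[1,m]},\qquad p_+=p_{[n-m+1,n]} .
\]
There is $C_0\ge1$, depending only on $f$ and $g$, such that $|q|$, $|p_\pm|$ and $|\partial_\xi p_I|$ are at most $C_0^n$ whenever $|t|\le1$ and $p_I(t,\xi)=0$. For a constant $K$ to be chosen, let
\[
h=\min\Big\{K,\ 3\ln C_0-\frac1n\ln\big(|q|\,|p_-|\,|p_+|\big)\Big\},\qquad
u(t)=\frac1n\sum_{p_I(t,\xi)=0}h(t,\xi),
\]
with roots counted by multiplicity. The function $h$ is continuous and plurisuperharmonic. Thus $u$ is continuous and nonnegative on the unit disk. It is superharmonic away from the finitely many $t$ with a multiple root, and therefore on the whole disk.

We first bound $u(0)$. At $t=0$ the roots are the numbers $f_x$, and
\[
q(0,f_x)=\nabla f(\theta+x\omega)\prod_{y\ne x}(f_x-f_y).
\]
For $m<x\le n-m$, the product $p_-p_+$ at $(0,f_x)$ consists of some of the factors $f_x-f_y$, $y\ne x$. Hence
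\[
h(0,f_x)\le\min\Big\{K,\ 3\ln C_0+\ln^+\frac1{|\nabla f(\theta+x\omega)|}+\frac2n\sum_{y\ne x}\ln^+\frac1{|f_x-f_y|}\Big\}.
\]
Let $\cR=\{\nabla f\ne0\}$ and $U(s)=\int_{\T^d}\ln^+|s-f(z)|^{-1}dz$. The function $U$ is integrable on $\R$, and $f$ maps Lebesgue measure on $\cR$ to an absolutely continuous measure. So $U\circ f<\infty$ almost everywhere on $\cR$.

For $x\ne y$, the points $\theta+x\omega$ and $\theta+y\omega$ are independent and uniform when $(\theta,\omega)$ is uniform. Conditioning on the first point and using Jensen's inequality, we get
\[
\iint1_\cR(\theta+x\omega)\,h(0,f_x)\,d\theta\,d\omega
\le\int_\cR\min\Big\{K,\ 3\ln C_0+\ln^+\frac1{|\nabla f|}+2U\circ f\Big\}.
\]
The right side is $o(K)$ by dominated convergence, and it does not depend on $n$. Fix $K$ so that it is at most $\kappa K$. Use $h\le K$ when $\theta+x\omega\notin\cR$, and for the $2m$ remaining values of $x$. For large $N$ this gives
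\begin{equation}\label{u0}
\int_\Omega\int u(0)\,d\theta\,d\omega\le K\big((1-|\cR|)\,|\Omega|+4\kappa\big).
\end{equation}

Now let $0<t\le1$, and let $\xi$ be a root with $h(t,\xi)<K$ and normalized eigenvector $\phi$. Each of $|q|,|p_-|,|p_+|$ exceeds $C_0^ne^{-Kn}$. By \eqref{res},
\[
|v(\phi)|=t^{-1}|q|/|\partial_\xi p_I|\ge e^{-Kn}.
\]
The eigenvalue equation gives $\phi(m+1)=t^{-m}p_-\,\phi(1)$. So $|\phi(1)|\le t^me^{Kn}$, and likewise $|\phi(n)|\le t^me^{Kn}$. Put $a=3K/b$, and choose $r_0\le r_1$ with $r_0^\kappa\le e^{-K(1+1/b)}$, where $r_1$ comes from Lemma \ref{seg}. For $t\le r_0$, the vector $\phi$ then satisfies (a) and (b) for the weak parameters.

There are at least $n(1-u(t)/K)$ such roots. The same applies to each of the boxes $I_1,I_4,I_7,\dots$, for which (c) is vacuous, and there are at least $N/3$ of these. Therefore
\[
\Zw_N(a;1/t,\omega)\ge1-\frac1K\int u(t)\,d\theta .
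\]
Average over $t\in(0,r)$ and integrate over $\Omega$. By Lemma \ref{seg} and \eqref{u0}, the result is at least
\[
|\Omega|-(1+\kappa)\big((1-|\cR|)|\Omega|+4\kappa\big)\ge|\cR|\,|\Omega|-6\kappa .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{ac}]
By the Borel--Cantelli lemma, almost every $\theta$ satisfies $\dist(\theta+n\omega,S)\ge c_\theta(1+|n|)^{-2/\gamma}$ for all $n$. We consider only such $\theta$. For every $\theta'$,
\begin{equation}\label{lipn}
|F(\theta'+n\omega)-F(\theta+n\omega)|\le C_\theta(1+|n|)^{2/\gamma}|\theta'-\theta| .
\end{equation}
Fix $j\le d$, let $s=\theta_j\in[0,1)$, and freeze the other coordinates. Let $\mathcal T$ be the set of triples $(s,E,\psi)$ in which $\psi$ is a moving eigenfunction with eigenvalue $E$ and $v_j(\psi)\neq0$. For two triples,
\[
(E'-E)\langle\psi,\psi'\rangle=\sum_n\big(F(\theta'+n\omega)-F(\theta+n\omega)\big)\psi(n)\psi'(n).
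\]
By \eqref{lipn}, the decay of $\psi$ and dominated convergence, $(E'-E)/(s'-s)\to v_j(\psi)$ as $(s',\psi')\to(s,\psi)$ in $\R\times\ell^2$ with $s'\ne s$. So each triple has an integer $k$ such that
\[
|s'-s|\le k|E'-E|\quad\text{whenever}\quad|s'-s|+\|\psi'-\psi\|\le1/k .
\]
Sort the triples by $k$ and use the separability of $\R\times\ell^2$. This splits $\mathcal T$ into countably many pieces, on each of which $s$ is a Lipschitz function of $E$. Hence the values of $s$ that occur with $E\in B$ form a null set. Fubini's theorem and a union over $j$ complete the proof.
\end{proof}

\end{document}
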